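\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,margin=2.6cm]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\CA}{\mathcal A}\newcommand{\CC}{\mathcal C}\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}\newcommand{\CK}{\mathcal K}\newcommand{\CN}{\mathcal N}
\newcommand{\CQ}{\mathcal Q}\newcommand{\one}{\mathbf 1}\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}\newcommand{\vs}{\varsigma}

\begin{document}

\title{Linear equations in primes along orbits of non-Pisot substitutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

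\begin{abstract}
We consider primitive substitution systems that are uniformly totally ergodic and whose lengths have a second characteristic root outside the unit circle. We prove that along the primes every orbit of such a system is equidistributed and is independent of every nilsequence. This gives a prime number theorem for the product of the system with any nilsystem, and asymptotics for linear patterns of primes at which the orbit visits prescribed sets. The examples include self-similar interval exchanges of higher genus. The key ingredient is a bilinear estimate up to the exponent $1/3$. We obtain it from an entropy and disjointness argument, which needs no quantitative bound on the Fourier coefficients of the orbit.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Main results}
Frantzikinakis and Host \cite{FH} proved that every sequence of linear block growth is logarithmically orthogonal to the M\"obius function. M\"obius randomness is meant to predict sums over primes, but a qualitative orthogonality statement does not control such sums, because the primes have density zero. In this article we pass to the primes for a class of sequences of linear block growth, and we do so in the strong form needed for counting linear patterns.

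Let $\sigma$ be a primitive substitution on an alphabet $\CA$ of $d$ letters, with Perron eigenvalue $\lambda$. Let $(Y,T)$ be its subshift and $\mu$ the unique invariant measure. For $b\in\CA$ put $\ell(b):=\lim_k\lambda^{-k}|\sigma^k(b)|$. We make two assumptions. The first is that the lengths deviate exponentially from their main term:
\begin{equation}\tag{D}
\limsup_{k\to\infty}\big||\sigma^k(b)|-\ell(b)\lambda^k\big|^{1/k}>1\quad\text{for some }b\in\CA .
\end{equation}
This holds whenever $\lambda$ is neither a Pisot nor a Salem number. The second is a uniform version of total ergodicity:
\begin{equation}\tag{U}
\lim_{I\to\infty}\ \sup_{q\ge1}\ \big\|\E_{0\le i<I}T^{iq}f\big\|_{L^2(\mu)}=0\quad\text{whenever }\int f\,d\mu=0 .
\end{equation}
A \emph{nilsequence} is a sequence $\chi(x)=\vartheta(g(x)\Gamma)$, where $G/\Gamma$ is a filtered nilmanifold with $G$ connected and simply connected, $\vartheta$ is Lipschitz, and $g$ is a polynomial sequence.

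\begin{theorem}\label{T:main}
Suppose that $\sigma$ satisfies \textup{(D)} and \textup{(U)}. Let $f\in C(Y)$ have zero integral and let $\chi$ be a nilsequence. Then
$$\lim_{X\to\infty}\frac1{\pi(X)}\sum_{p\le X}f(T^py)\,\chi(p)=0,$$
uniformly in $y\in Y$ and in the polynomial sequence $g$.
\end{theorem}

For a nilsystem $(Z,S)$ and $z\in Z$, the measures $\E_{p\le X}\delta_{S^pz}$ have a limit $\mu_z$ by \cite{GT10,GT12b}. Hence we get the following.

\begin{corollary}\label{C:pnt}
Assume \textup{(D)} and \textup{(U)}. For every $y\in Y$ the sequence $(T^py)_p$ is equidistributed for $\mu$. More generally, for every nilsystem $(Z,S)$ and $z\in Z$, the sequence $(T^py,S^pz)_p$ is equidistributed for $\mu\times\mu_z$.
\end{corollary}

The complexity of these products can grow like an arbitrarily large power. The next result is the reason for allowing all nilsequences. We write $\Lambda$ for the von Mangoldt function.

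\begin{theorem}\label{T:linear}
Assume \textup{(D)} and \textup{(U)}. Let $\psi_1,\dots,\psi_t\colon\Z^r\to\Z$ be non-constant affine forms with pairwise independent linear parts, and let $f_1,\dots,f_t\in C(Y)$. Then for all $y_1,\dots,y_t\in Y$ and all convex $K\subset[-X,X]^r$ on which the forms are positive,
$$\sum_{x\in K\cap\Z^r}\prod_{i=1}^t\Lambda(\psi_i(x))\,f_i(T^{\psi_i(x)}y_i)=\mathfrak S\,\mathrm{vol}(K)\prod_{i=1}^t\int f_i\,d\mu+o(X^r),$$
where $\mathfrak S$ is the Hardy--Littlewood singular series of the forms.
\end{theorem}

For instance, given $y\in Y$ and any letters $b_1,\dots,b_t$, there are infinitely many arithmetic progressions of primes $p_1,\dots,p_t$ with $y_{p_i}=b_i$ for all $i$.

There is a simple test for (U). Let $[\mathsf w]\in\Z^d$ be the vector that counts the letters of a word $\mathsf w$, and let $L_k$ be the linear form with $L_k([\mathsf w])=|\sigma^k(\mathsf w)|$. We call $[\mathsf w]$ a \emph{return vector} if $\mathsf w$ followed by its own first letter occurs in $Y$.

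\begin{proposition}\label{P:U}
If some integer combination $v$ of return vectors satisfies $L_k(v)=\pm1$ for all $k$, then \textup{(U)} holds.
\end{proposition}

\begin{remark}
An example is $a\mapsto ac$, $b\mapsto abbb$, $c\mapsto abbcc$. Here $[b]$, $[c]$ and $[ac]$ are return vectors, the incidence matrix fixes $v=[a]+[b]-[c]$, and its other eigenvalues are $(5\pm\sqrt5)/2$.
\end{remark}

\begin{corollary}\label{C:iet}
Let $T$ be an interval exchange that reverses the order of an odd number of intervals and is periodic under Rauzy--Veech induction. Suppose that its dilatation is neither a Pisot nor a Salem number. Then Theorems~\ref{T:main} and \ref{T:linear} and Corollary~\ref{C:pnt} hold for every orbit of $T$, with $\mu$ the Lebesgue measure.
\end{corollary}

\subsection{Proof strategy and a key disjointness result}
By approximation we may assume that $f$ is locally constant, and that $f$ and $\vartheta$ are real and bounded by $1$. Put $a(x):=f(T^xy)$. Let $\nu_w$ be the indicator function of the integers with no prime factor $\le w$, normalised to have mean $1$.

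\begin{theorem}[Disjointness of large dilates]\label{T:II}
Assume \textup{(D)} and \textup{(U)}, and fix $\eps,\eta,\kappa\in(0,1)$. Let $X^\eps\le N\le X^{1/3-\eta}$, and let $\CN$ be the set of primes in $(N,(1+\kappa)N]$. Then, uniformly in $y$ and $N$,
$$\E_{n,n'\in\CN}\ \sup_g\Big|\E_{m\le X/N}\,\nu_{\sqrt{\log X}}(m)\,a(nm)\,a(n'm)\,\vartheta(g(m)\Gamma)\Big|\longrightarrow0\qquad(X\to\infty).$$
\end{theorem}

Sieve methods reduce Theorem~\ref{T:main} to this statement. The idea of its proof is as follows. The positions of $nm$ and $n'm$ inside blocks $\sigma^k(b)$ of length about $N$ take about $N^2$ values, and $m$ takes many more values than this. So there are many pairs $m,\wt m$ for which both orbits agree for a while and then separate.

If the two dilates correlate, then (U) forces them to separate, in a suitable sense, at the same time. But the possible separation times for $n$ and for $n'$ come from two tilings in generic relative position. Hence there is no separation at all, and this contradicts (D). The nilsequence is not included in the count of positions: a word that correlates with a nilsequence nearly determines the relevant part of it.

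\subsection{Comparison with existing results}
Prime number theorems are known for nilsystems \cite{GT12b}, for sums of digits and automatic sequences \cite{MR,Mu}, for the Zeckendorf sum of digits \cite{DMS}, and for analytic skew products \cite{KLR}. These proofs use a rotation or an odometer underlying the system. Bourgain \cite{Bo} and Ferenczi and Mauduit \cite{FM} treat certain weakly mixing systems of finite rank, including some interval exchanges, under the assumption of very long repetitions. Our systems are weakly mixing and we make no such assumption.

Several ideas below are borrowed. Lemma~\ref{L:repeat} combines the large sieve with the counting argument of Gallagher's larger sieve \cite{Ga}, and it plays the role that Tao's identity plays in \cite{FH}. The exponents $1/2$ and $1/3$ in the sieve are those of Duke, Friedlander and Iwaniec \cite{DFI}. Proving disjointness from the way in which nearby orbits separate goes back to Ratner \cite{Ra}. Working at a typical scale follows Furstenberg and Hochman--Shmerkin \cite{HS}. We also use overlaps of tiles as in \cite{So} and the cocycles of \cite{Bu}. Proposition~\ref{P:U} is a uniform form of Veech's criterion \cite{Ve}; compare \cite{Ro}.

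\subsection{Further comments and a conjecture}
Our results have no error term. Assumption (D) excludes Pisot substitutions, and we can verify (U) only through Proposition~\ref{P:U}, so a typical non-Pisot substitution is not covered. Apart from weak mixing, the two assumptions are used only in Theorem~\ref{T:II}.

\begin{conjecture*}
Theorems~\ref{T:main} and \ref{T:linear} hold for every uniquely ergodic weakly mixing subshift of polynomial block growth.
\end{conjecture*}

\subsection{Notation and conventions}
We write $c_q$ for the Ramanujan sum and $P^-(x)$ for the least prime factor of $x$. The letters $c$ and $C$ denote positive constants. Constants may depend on $\sigma$, $f$, $G/\Gamma$, $\vartheta$ and the fixed parameters, but never on $y$ or $g$.

\section{Background}

\subsubsection*{Substitutions}
The subshift $Y$ has $O(H)$ words of length $H$, and each of them occurs in every word of $Y$ of length $CH$ \cite{DHS}. We fix nested decompositions of $y$ into words $\sigma^k(b)$, such that for each $k$ the sequence of letters $b$ belongs to $Y$. They partition $\Z$ into \emph{$k$-tiles}, each of which has a \emph{type} $b$.

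Let $a_{k,b}(x)$ be the value of $f$ read at position $x$ of $\sigma^k(b)$, and $0$ if the window on which $f$ depends does not fit inside this word. On a $k$-tile of type $b$ with left endpoint $x_0$ we have $a(x)=a_{k,b}(x-x_0)$, except at $O(1)$ points. We extend $\ell$ linearly to $\Z^d$.

We replace $\sigma$ by a power so that no quotient of distinct non-zero eigenvalues of its incidence matrix $M_\sigma$ is a root of unity. Let
$$\CK:=\{v\in\Z^d\colon L_k(v)=0\text{ for all }k\ge d\}.$$
By the Skolem--Mahler--Lech theorem, if $v\notin\CK$, then $L_k(v)\ne0$ for all large $k$. By (D), the complex span of the forms $L_k$, $k\ge d$, contains a form $\ell'\neq0$ with $\ell'\circ M_\sigma=\lambda'\ell'$ and $1<|\lambda'|<\lambda$. This form vanishes on $\CK$.

\subsubsection*{Nilsequences}
We say that a bounded sequence has \emph{polynomial complexity} if, for each $H$, its words of length $H$ lie within $1/H$, in the sup norm, of a set of at most $CH^C$ words. This property is preserved by products. We use four facts.

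(N1) Nilsequences have polynomial complexity, uniformly in $g$. Indeed, after multiplying $g$ on the right by a $\Gamma$-valued polynomial, its Taylor coefficients are bounded, and $g(i)$ depends on them with Lipschitz constant $H^{O(1)}$ for $|i|\le H$.

(N2) We use two theorems of \cite{GT12a}. First, if $g$ is not $\delta$-equidistributed on $[H]$ in a $1/\delta$-rational nilmanifold, then some non-trivial horizontal character $\xi$ of size $O(\delta^{-O(1)})$ has $\|\xi\circ g\|_{C^\infty[H]}\ll\delta^{-O(1)}$. Conversely, such a character obstructs total equidistribution. Second, given $M_0$ and $A$, there are $M\in[M_0,M_0^{O_A(1)}]$ and a factorisation $g=g_1g_2g_3$. Here $g_1$ is $(M,H)$-smooth, $g_2$ is totally $M^{-A}$-equidistributed in the nilmanifold of an $M$-rational connected subgroup $G'$, and $g_3$ is $M$-rational with period at most $M$ modulo $\Gamma$.

(N3) Along an ultrafilter with $H\to\infty$, one may take $G'$ and the denominators of $g_3$ to be fixed \cite[Appendix~D]{GTZ}. Then $g_1(\lfloor tH\rfloor)$ converges to a continuous path. The sequence $g_2$ equidistributes on each residue class in each interval $[t_1H,t_2H]$, modulo each lattice of $G'$ commensurable with $\Gamma\cap G'$.

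(N4) We have $\sum_{x\le X}a(x)\chi(x)=o(X)$, uniformly in $y$ and $g$. To see this, note that (U) implies weak mixing, since an eigenfunction is nearly invariant under some $T^q$. By unique ergodicity and the vanishing of cubic averages \cite{HK}, any given Gowers norm of $a$ is small on most windows of a large fixed length. On such windows $a$ has small correlation with $\chi$.

\section{Reduction to the disjointness result}

\subsection{Sequences with repeated blocks}

\begin{lemma}\label{L:repeat}
Let $x_1,\dots,x_J$ be distinct integers. Let $F_1,\dots,F_J$ be functions bounded by $1$ and supported in a fixed interval of length $H$, at most $P$ of them distinct. Let $\CQ\subset(Q,2Q]$, and suppose that each difference $x_i-x_j\ne0$ has at most $\tau$ divisors in $\CQ$. Then
$$\sum_{q\in\CQ}\frac1q\sum_{i\le J}\Big|\sum_xF_i(x)c_q(x_i+x)\Big|\ll JH\Big(\frac\tau Q+\frac PJ\Big)^{1/2}\Big(1+\frac{Q^2}H\Big)^{1/2}.$$
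\end{lemma}

\begin{proof}
Consider the $J'$ indices with $F_i$ equal to a given $F$, and let $n_q(r)$ count those with $x_i\equiv r\pmod q$. Counting pairs gives $\sum_q\sum_rn_q(r)^2\le2QJ'+\tau J'^2$. By Parseval's identity and the large sieve,
$$\sum_q\frac1q\sum_{r\bmod q}\Big|\sum_xF(x)c_q(r+x)\Big|^2=\sum_q\sum_{(r,q)=1}|\widehat F(r/q)|^2\ll(H+Q^2)H .$$
Apply the Cauchy--Schwarz inequality in $(q,r)$, and sum over $F$ using $\sum\sqrt{J'}\le\sqrt{PJ}$.
\end{proof}

We use the expansion $\nu_w=\sum_q\boldsymbol\mu(q)c_q/\varphi(q)$, in which $q$ runs over the divisors of $\prod_{p\le w}p$ and $\boldsymbol\mu$ is the M\"obius function.

\begin{lemma}\label{L:small}
Let $F$ have polynomial complexity on an interval $I$. For $Q\le|I|^c$ we have
$$\sum_{Q<q\le2Q}\frac1q\Big|\sum_{x\in I}F(x)c_q(x)\Big|\ll|I|\,Q^{-1/3}.$$
Consequently, $\sum_IF\cdot(\nu_w-\nu_{w_0})\ll|I|\,w_0^{-1/4}+X^{o(1)}$ for $w_0\le w\le\sqrt{\log X}$.
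\end{lemma}

\begin{proof}
Cut $I$ into pieces of length about $Q^{2C+3}$, and cut these into blocks of length $H=Q^2$. Apply Lemma~\ref{L:repeat} on each piece to the approximating words, with $P\ll Q^{2C}$ and $\tau=Q^{o(1)}$. The second claim follows because $\prod_{p\le w}p=X^{o(1)}$.
\end{proof}

\subsection{Large prime moduli}

\begin{lemma}\label{L:nilAP}
Let $\chi$ be a nilsequence on $[H]$, with $H\ll X$, and let $Q\le HX^{-\eta/2}$. For all but $O(QX^{-c})$ integers $q\in(Q,2Q]$ with $P^-(q)>X^{1/4}$, the mean of $\chi$ on every residue class modulo $q$ is within $O(X^{-c})$ of its mean on $[H]$.
\end{lemma}

\begin{proof}
We follow the type I argument of \cite[Section~3]{GT12b}. Factorise $g$ by (N2), with $A$ large and $M_0$ a very small power of $X$. The period $r$ of $g_3$ is then coprime to $q$. Cut $[H]$ into progressions of step $r$ and length $H/M^{O(1)}$. On each of them $\chi$ is within $O(1/M)$ of an $M^{O(1)}$-Lipschitz function of $g_2$, on a cover of degree $M^{O(1)}$.

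Suppose that the conclusion fails, with error $C/M$, for $Q/M$ values of $q$. By (N2) and the pigeonhole principle there is a non-trivial horizontal character $\xi$ of size $M^{O(1)}$ with the following property. For $Q/M^{O(1)}$ values of $q$, the polynomial $\xi(g_2(x))=\sum_{j\le D}\alpha_jx^j$ has smoothness norm $M^{O(1)}$ on some progression in $[H]$ of step $qr$ and length $H/(QM^{O(1)})$.

For these $q$ we have $\|D!(qr)^D\alpha_D\|\ll M^{O(1)}(Q/H)^D$. Waring's problem and Vinogradov's lemma, used as in \cite{GT12b}, give $1\le r'\le M^{O(1)}$ with $\|r'\alpha_D\|\ll M^{O(1)}H^{-D}$. After multiplying $\xi$ by $r'$, the top term is smooth on all the progressions, so we can repeat the argument for $\alpha_{D-1},\dots,\alpha_1$. The resulting character contradicts total $M^{-A}$-equidistribution, since the exponents $O(1)$ do not depend on $A$.
\end{proof}

\begin{proposition}\label{P:I}
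For every nilsequence $\chi$,
$$\sum_{X^{1/4}<p\le X^{1/2-\eta}}\frac1p\Big|\sum_{x\le X}a(x)\chi(x)c_p(x)\Big|\ll X^{1-c}.$$
\end{proposition}

\begin{proof}
The left side equals $\sum_{x\le X}a\chi B$, where $B(x)=\sum_p\epsilon_p(\one_{p|x}-1/p)=O(1)$ and $|\epsilon_p|=1$. Take $k$ with $H:=\lambda^k\asymp X^{1-\eta}$. Let $x_i$ be the left endpoints of the $k$-tiles of type $b$ in $[1,X]$. By the Cauchy--Schwarz inequality, the square of their contribution is
$$\ll X^{2\eta}+H\sum_{i,j}\Big|\sum_{0\le x<|\sigma^k(b)|}\chi(x_i+x)\overline{\chi(x_j+x)}\,B(x_i+x)\overline{B(x_j+x)}\Big| .$$
The terms $i=j$ contribute $O(X^{2-\eta})$. For $i\ne j$, expand the inner sum over pairs of primes $p,p'$. The pairs with $p=p'$ give $O(HX^{-1/4})$, since $O(1)$ of these primes divide $x_i-x_j$. A pair with $p\ne p'$ gives $O(H/pp')$. By Lemma~\ref{L:nilAP} it gives $O(HX^{-c}/pp')$, unless one of $p$, $p'$, $pp'$ is exceptional. Summing completes the proof.
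\end{proof}

\subsection{Proof of Theorem~\ref{T:main} assuming Theorem~\ref{T:II}}
We choose small parameters $\eta,\gamma,\eps,\kappa$ in this order, and show that $\sum_{p\le X}a(p)\chi(p)\ll\eta X/\log X$ for large $X$, with an absolute implied constant. Let $R$ be the indicator function of $P^-(x)>X^\eps$. Put $V_w:=\prod_{p\le w}(1-1/p)$, $V:=V_{X^\eps}$ and $z:=(\log X)^{20}$.

\subsubsection*{Sieve weights}
Let $B(x)=\sum_{e|x}b_e$, with $|b_e|\le1$ supported on $e\le X$ with $P^-(e)>z$, and let $\bar B:=\sum b_e/e$. Expand $B$ and $\nu_z$ in Ramanujan sums. Rankin's trick allows us to discard the terms of $\nu_z$ with modulus above $X^\gamma$. For bounded $F$ and $X^{1/2}\le X'\le X$ we get
\begin{equation}\label{E:expand}
\sum_{x\le X'}F\nu_z\cdot(B-\bar B)\ll(\log X)^2\sum_{q}\frac1q\Big|\sum_{x\le X'}Fc_q\Big|+\frac{X'}{(\log X)^{10}} .
\end{equation}
Here $q=q_0q_1$, where $q_0\le X^\gamma$ divides $\prod_{p\le z}p$, and $q_1>1$ divides some $e$ with $b_e\ne0$.

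Let $\beta\geq0$ be the upper bound sieve of level $X^\gamma$ for the primes in $(z,X^\eps]$ given by the fundamental lemma \cite[Chapter~6]{IK}. Then $R\le V_z\nu_z\beta$ and $V_z\bar\beta\ll V$. By that lemma and \eqref{E:expand} with $F=1$, if $\eps$ is small enough, then
\begin{equation}\label{E:fund}
\sum_{x\le X'}(V_z\nu_z\beta-R)\ll e^{-\gamma/\eps}VX'\ll\eta X'/\log X .
\end{equation}

\subsubsection*{Decomposition}
Let $\varpi(x):=1-\#\{p\mid x\colon X^{1/3-\eta}<p\le X^{1/2-\eta}\}$. Among the $x\le X$ with $P^-(x)>X^{1/3-\eta}$, this is the indicator function of the primes, with $O(\eta X/\log X)$ exceptions. The exceptions are at most $X^{1-2\eta}$, or have three prime factors, or have two prime factors above $X^{1/2-\eta}$. Hence
\begin{equation}\label{E:decomp}
\sum_{p\le X}a\chi(p)=\sum_{x\le X}a\chi R\varpi(x)-\sum_{\substack{X^\eps<n\le X^{1/3-\eta}\\ n\text{ prime}}}\ \sum_{\substack{m\le X/n\\P^-(m)\ge n}}\varpi(m)\,a\chi(nm)+O\Big(\frac{\eta X}{\log X}\Big).
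\end{equation}

\subsubsection*{The first sum}
By \eqref{E:fund}, with $X'=X$ and $X'=X/p$, we may replace $R$ by $V_z\nu_z\beta$. Apply \eqref{E:expand} with $B=\beta\varpi$. By Lemma~\ref{L:small}, the moduli $z<q\le X^{2\gamma}$ contribute $O(X(\log X)^{-4})$. The other moduli have the form $q'p$ with $q'\le X^{2\gamma}$ and $p$ as in the definition of $\varpi$. Write $c_{q'}$ as a sum of linear phases and absorb these into $\chi$. By Proposition~\ref{P:I}, these moduli contribute $O(X^{1-c+3\gamma})$.

There remains $V_z\bar B\sum a\chi\nu_z$, where $V_z\bar B\ll V$. Here $\sum a\chi\nu_z=o(X)$, by Lemma~\ref{L:small} for large moduli and by (N4) for bounded ones.

\subsubsection*{The second sum}
Split the range of $n$ into intervals $(N,(1+\kappa)N]$. Replace the conditions on $m$ by $m\le X/N$ and $P^-(m)>N$. By the upper bound sieve the total error is $O_\eps(\kappa VX)$, which is acceptable. By the Cauchy--Schwarz inequality and $R\le V_z\nu_z\beta$, it is enough to show that
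\begin{equation}\label{E:CS}
\E_{m\le X/N}\,V_z\nu_z\beta(m)\,\big|\E_{n\in\CN}\,a\chi(nm)\big|^2=o(V).
\end{equation}

Let $F(m)=a\chi(nm)\cdot a\chi(n'm)$ and $H=X^{4\gamma}$. The words of length $H$ of $F$ lie within $1/H$ of $P\ll N^2H^C$ words, and there are $J\asymp X/(NH)$ blocks. Thus $P/J\ll X^{-\eta}$. An integer up to $X$ has $O(Q(\log X)/z)$ divisors up to $2Q$ that have a prime factor above $z$. So Lemma~\ref{L:repeat} and \eqref{E:expand} allow us to replace $\beta$ by $\bar\beta$ in \eqref{E:CS}, with error $O((\log X)^{-6})$. Finally $\nu_z\ll\nu_{\sqrt{\log X}}$ pointwise, and \eqref{E:CS} follows from Theorem~\ref{T:II} applied on $(G/\Gamma)^2$. \qed

\subsection{Proof of Theorem~\ref{T:linear}}
For constant $f_i$ this is the theorem of Green, Tao and Ziegler \cite{GT10,GT12b,GTZ}. So we may assume that $\int f_1\,d\mu=0$. For fixed coprime $W$ and $b$, Theorem~\ref{T:main} shows that
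$$x\mapsto\tfrac{\varphi(W)}W\Lambda(Wx+b)\,f_1(T^{Wx+b}y_1)$$
has correlation $o(1)$ with all nilsequences of bounded complexity. The same therefore holds if $W=\prod_{p\le w}p$ and $w\to\infty$ slowly enough. These functions have pseudorandom majorants \cite[Proposition~6.4]{GT10}. By \cite[Proposition~10.1]{GT10} and \cite{GTZ}, their Gowers norms of every order are $o(1)$. Splitting $K$ into residue classes modulo $W$ and applying the generalised von Neumann theorem \cite[Proposition~7.1]{GT10} completes the proof. \qed

\section{The two dilates at a typical scale}

\subsection{The limit space}
Suppose that Theorem~\ref{T:II} fails along a sequence $X\to\infty$. Put
$$w:=\sqrt{\log X},\quad W:=\prod_{p\le w}p=X^{o(1)},\quad \nu:=\nu_w,\quad F(m):=a(nm)a(n'm),$$
and from now on let $\gamma:=\eta/10$. Choose independently and uniformly $n,n'\in\CN$, an integer $m\le X/N$ coprime to $W$, and an integer $k\in[k_0,k_1]$, where $\lambda^{k_0}\asymp NX^\gamma$ and $\lambda^{k_1}\asymp X^{1-\gamma}$. There are $\delta>0$, and signs and polynomial sequences $g$ depending on $(X,n,n')$, such that
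\begin{equation}\label{E:fail}
\E\big(\pm F(m)\,\vartheta(g(m)\Gamma)\big)\ge\delta .
\end{equation}

Fix a non-principal ultrafilter on the sequence of $X$, and write $\lim$ for limits along it. Let $(\Omega,\P)$ be the ultraproduct of these finite probability spaces, with its Loeb measure. Its points are written $\omega=(n,n',m,k)$. Limits of uniformly bounded random variables are measurable, and expectation commutes with $\lim$. For $j\ge0$ and $t\in\R$, the map
$$\omega\mapsto\omega_{j,t}:=\big(n,\,n',\,m+W\lfloor t\lambda^k/(NW)\rfloor,\,k-j\big)$$
is defined almost everywhere and preserves $\P$.

Let $x_0$ and $x_0'$ be the left endpoints of the $k$-tiles containing $nm$ and $n'm$. Put
$$u:=\lim n/N,\qquad s:=\lim\,(nm-x_0)/\lambda^k,$$
and define $u',s'$ in the same way. Then $u,u'\in[1,2]$. The laws of $s$ and $s'$ have bounded densities, and the law of $u'/u$ has no atoms.

\begin{lemma}[Transversality]\label{L:trans}
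Let $\mathcal T\subset\R$ be countable. Almost surely, there are no $\tau,\tau'\in\mathcal T$ with $(s-\tau)/u=(s'-\tau')/u'$.
\end{lemma}

\begin{proof}
Enlarge $\mathcal T$ to a countable field containing $\lambda$ and the numbers $\ell(b)$. Let $\Omega_1$ be the event that a solution exists. Almost surely $u'/u\notin\mathcal T$, and then the solution is unique. The map $\omega\mapsto\omega_{1,0}$ replaces $s$ by an element of $\lambda s+\mathcal T$, and likewise for $s'$. So it maps $\Omega_1$ into itself and multiplies $s-\tau$ by $\lambda$. As it preserves $\P$, we have $s=\tau$ almost everywhere on $\Omega_1$. Hence $\Omega_1$ is null.
\end{proof}

To each $\omega$ we attach a Hilbert space $\CH_\omega$. It is the completion of the space of uniformly bounded sequences of real functions supported on $|i|\ll\lambda^k/N$, with
$$\langle F_1,F_2\rangle:=\lim\frac N{\lambda^k}\sum_i\nu(m+i)F_1(i)F_2(i).$$
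For a bounded interval $I\subset\R$, we write $\langle\cdot,\cdot\rangle_I$ for the same sum restricted to $iN/\lambda^k\in I$. We regard a function of $m$ as a function of $i$ by evaluating it at $m+i$.

\subsection{Local correlations}
Let $\Gamma_l$ be the subgroup of $\Gamma$ generated by the $l!$-th powers. Let $\CC$ be a countable algebra over $\mathbb Q$ of real Lipschitz functions on the spaces $G/\Gamma_l\times\Z/l!\Z$, dense among the continuous functions for each $l$ and containing $\vartheta$. We evaluate $h\in\CC$ at $m$ as $h(g(m)\Gamma_l,m)$.

\begin{lemma}\label{L:const}
For almost every $\omega$ and every $h\in\CC$ there are numbers $A_\omega(h)$ and $C_\omega(h)$ such that, for every bounded interval $I$,
$$\langle1,h\rangle_I=A_\omega(h)|I|,\qquad\langle F,h\rangle_I=C_\omega(h)|I| .$$
Moreover $|C_\omega(\vartheta)|\ge\delta/2$ on the ultraproduct $\CG$ of events that depend only on $(n,n',m)$ and have probability at least $\delta/2$.
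\end{lemma}

\begin{proof}
Fix $n,n'$. The averages of $h$, or of $Fh$, over the admissible $m$ in dyadic intervals of length $2^r$ form a bounded reversed martingale. Its increments are orthogonal. So for fixed $J$, its oscillation over $|r-\log_2(\lambda^k/N)|\le J$ tends to $0$ in mean square, on average over $k$. Letting $J\to\infty$ gives the first claim.

For the second, use the martingale of $\pm F\vartheta$, and let $\CG$ be the event that it never falls below $\delta/2$. Optional stopping and \eqref{E:fail} give $\delta\le\P(\CG)+\delta/2$.
\end{proof}

Let $\CC_\omega$ be the completion of $\CC$ for the norm $\|h\|_\omega:=A_\omega(h^2)^{1/2}$. The functional $C_\omega$ is represented by a vector $F^\flat_\omega\in\CC_\omega$. Its norm is at most $1$, and at least $\delta/2$ on $\CG$. An element of $\CC_\omega$, restricted to a bounded interval, defines an element of $\CH_\omega$.

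\subsection{Templates}
A \emph{template} $\psi$ is a family of functions
$$\psi_k(x)=\sum_{b,v}\alpha_{b,v}\,a_{k,b}(x-L_k(v)),$$
where the sum is over finitely many $(b,v)\in\CA\times\Z^d$ and the coefficients are rational and independent of $k$. It defines the vector $\psi^\omega(i):=\psi_k(n(m+i)-x_0)$ of $\CH_\omega$. Let $P_\omega$ be the orthogonal projection onto the closed span of these countably many vectors.

Templates are sampled only along multiples of $n$. The next lemma removes this restriction. For fixed $w_0$ and a residue $r$ modulo $W_0:=\prod_{p\le w_0}p$, put
$$[\psi,\wt\psi]_{k,w_0,r}:=\lim\lambda^{-k}\sum_{x\in\Z}\nu_{w_0}(r+x)\,\psi_k(x)\wt\psi_k(x).$$

\begin{lemma}\label{L:dec}
For almost every $\omega$, all templates $\psi,\wt\psi$ and all $w_0$,
$$u\,\langle\psi^\omega,\wt\psi^\omega\rangle=[\psi,\wt\psi]_{k,w_0,x_0}+O_{\psi,\wt\psi}(w_0^{-1/4}).$$
\end{lemma}

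\begin{proof}
Since $\nu(nm)=\nu(m)$ and $n\one_{n|x}=1+c_n(x)$, the left side is
$$\lim\lambda^{-k}\sum_x\nu(x_0+x)\psi_k(x)\wt\psi_k(x)\big(1+c_n(x_0+x)\big).$$
The term $1$ is handled by Lemma~\ref{L:small}. For the other term, apply Lemma~\ref{L:repeat} to the endpoints of the $k$-tiles meeting $[1,2X]$, with $\CQ=\CN$, $H\asymp\lambda^k$, $J\asymp X/\lambda^k$, $P\le W$ and $\tau=O(1)$. The resulting bound for its mean absolute value is
$$X^{o(1)}\Big(\frac1N+\frac{\lambda^k}X\Big)^{1/2}\Big(1+\frac{N^2}{\lambda^k}\Big)^{1/2}=o(1).\qedhere$$
\end{proof}

\section{Pairs of nearby orbits}

Let $Z_k(m)$ consist of $m\bmod W$, the types of the $k$-tiles containing $nm$ and $n'm$, and the offsets $nm-x_0$ and $n'm-x_0'$. Then $Z_{k+1}$ determines $Z_k$. Given $n,n',k$, let $\wt m$ be a conditionally independent copy of $m$ given $Z_k$. In the ultraproduct we get a random pair $(\omega,\wt\omega)$. Both of its marginals are $\P$, and $\CH_\omega=\CH_{\wt\omega}$.

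\subsection{Coherent pairs}
For $h,\wt h\in\CC$, consider $h(m+i)-\wt h(\wt m+i)$. The proof of the next lemma shows that its squared norm on $I$ is $\int_ID_{h,\wt h}(t)\,dt$, for a continuous function $D_{h,\wt h}$. We say that the pair is \emph{$\delta'$-coherent} if for every $t\in\R$ and $\vs>0$ there are $h,\wt h\in\CC$ with
$$\|\wt h\|_{\wt\omega}\le1,\qquad C_{\wt\omega}(\wt h)\ge\delta',\qquad D_{h,\wt h}(t)<\vs^2 .$$
It is \emph{coherent} if this holds for some $\delta'>0$. Thus the two nilsequences share, at all times, a component that correlates with $F$.

\begin{lemma}\label{L:coh}
For almost every pair, if $\langle F^\flat_\omega,F^\flat_{\wt\omega}\rangle_I\ne0$ for some $I$, then the pair is coherent.
\end{lemma}

\begin{proof}
Apply (N3) to $i\mapsto(g(m+i),g(\wt m+i))$ with $H=\lambda^k/N$. We get a connected subgroup $E\le G^2$ and a continuous path $(\epsilon_1(t),\epsilon_2(t))$, equal to the identity at $t=0$, with the following property. Fix $l$, and restrict $i$ to a residue class of sufficiently divisible modulus. Then the distribution of this sequence in $(G/\Gamma_l)^2$ near time $t$ is the translate by $(\epsilon_1(t),\epsilon_2(t))$ of the Haar measure on a compact $E$-orbit. By Lemma~\ref{L:small}, the weight $\nu$ simply averages over the classes in which $m+i$ is reduced. In particular $D_{h,\wt h}$ exists and is continuous.

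Let $E_1,E_2$ be the projections of $E$, and let $K:=\{x\colon(1,x)\in E\}$, a normal subgroup of $E_2$. By Lemma~\ref{L:const}, the second marginal on each reduced class does not depend on $t$. By continuity, $\epsilon_2(t)\in E_2$. So the joint distribution is invariant under $1\times K$ for every $t$. The hypothesis now implies that the projection $\phi$ of $F^\flat_{\wt\omega}$ onto the $K$-invariant vectors of $\CC_{\wt\omega}$ is non-zero. We have $C_{\wt\omega}(\phi)=\|\phi\|^2_{\wt\omega}$.

It remains to see that, for the joint distribution at any time $t$, the vector $\phi$ is a function of the first coordinate and the residue class. We can approximate $\phi$ by $K$-invariant functions of finite level $l$. On a compact orbit $E/\Delta$, such a function factors through $E_1/\Delta_1$, where $\Delta_1$ is the projection of $\Delta$. The group $\Delta_1$ has finite index in the stabiliser in $E_1$ of the first coordinate in $G/\Gamma_l$. So it contains the stabiliser of the first coordinate in $G/\Gamma_{l'}$ for large $l'$. Passing to level $l'$ and to finer residue classes proves the claim. Approximating by elements of $\CC$, we get coherence with $\delta'=\|\phi\|_{\wt\omega}/2$.
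\end{proof}

Let $\zeta\in Y$ be the limit of the sequence of types of $k$-tiles, indexed so that tile $0$ contains $nm$. Define $\wt\zeta,\zeta',\wt\zeta'$ in the same way from $n\wt m$, $n'm$ and $n'\wt m$. Thus $\zeta_0=\wt\zeta_0$ and $\zeta'_0=\wt\zeta'_0$. The next result is where the exponent $1/3$ is used.

\begin{proposition}[Entropy growth]\label{P:growth}
For every $\vs>0$ and all large $j$, the following holds with positive probability. The pair is coherent, and either $\zeta$ and $\wt\zeta$, or $\zeta'$ and $\wt\zeta'$, contain the same word $\sigma^j(b)$ at positions that cover the index $0$, are distinct, and differ by at most $\vs\lambda^j$.
\end{proposition}

\begin{proof}
Let $p_k(m)$ be the probability, given $n,n'$, of the value $Z_k(m)$. The variable $Z_{k_0+j}$ takes at most $N^2X^{3\gamma}$ values, so $p_{k_0+j}(m)\ge N^{-2}X^{-4\gamma}$ with probability $1-o(1)$. Only $O(X^\gamma)$ of the $k_1$-tiles meet $[1,2X]$, so $p_{k_1}(m)\le NX^{2\gamma-1}$. The quotient of these bounds is at least $X^{2\eta}$.

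Put $\iota:=\log(p_k/p_{k+j})\ge0$. Summing over $k$ and telescoping, we get $\E(\iota\one_\CG)\ge cj$. Given $Z_k$, the variable $Z_{k+j}$ takes $O(\lambda^{2j})$ values, so $\E\iota^2\ll j^2$. Hence $\CG\cap\{\iota\ge cj/2\}$ has probability bounded below independently of $j$. For a small $\rho>0$ independent of $j$, the same is true of its subset $\CG'$ on which $nm$ and $n'm$ are at distance at least $\rho\lambda^k$ from the ends of their $k$-tiles. On $\CG'$, the restriction of $F$ to $I:=[-\rho/4,\rho/4]$ is determined by $Z_k$.

Let $Z^*$ record the types of the two $(k+j)$-tiles and the offsets in them to precision $c\vs\lambda^{k+j}$. It takes $O_\vs(1)$ values. By conditional independence and the Cauchy--Schwarz inequality,
$$\E\Big(\one_{\CG'}(\omega)\one_{\CG'}(\wt\omega)\one_{Z^*(m)=Z^*(\wt m)}\langle F^\flat_\omega,F^\flat_{\wt\omega}\rangle_I\Big)\gg_\vs\Big(\E\,\one_{\CG'}\langle F^\flat_\omega,F\rangle_I\Big)^2\gg1 .$$
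To apply these two tools on the finite spaces, first approximate $\omega\mapsto F^\flat_\omega$ in mean square by a map with finitely many values in $\CC$ whose level sets are ultraproducts.

Pairs with $Z_{k+j}(m)=Z_{k+j}(\wt m)$ contribute $O(e^{-cj/2})$ to the left side. So for large $j$, with positive probability the values of $Z^*$ agree, those of $Z_{k+j}$ differ, and the inner product is non-zero. Since the values of $Z_k$ agree, Lemma~\ref{L:coh} completes the proof.
\end{proof}

\subsection{Bounded displacement passes from one dilate to the other}
Let $v,v'\in\Z^d$. We say that two points $\omega,\wt\omega\in\Omega$ are \emph{$(v,v')$-related} if they have the same $n,n',k$, if $m\equiv\wt m\pmod W$, and if
$$(nm-x_0)-(n\wt m-\wt x_0)=L_k(v),\qquad(n'm-x'_0)-(n'\wt m-\wt x'_0)=L_k(v').$$
A template translated by $L_k(v)$ is again a template. So related points satisfy $P_\omega=P_{\wt\omega}$. Let $\ell_*:=\max_b\ell(b)$.

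\begin{lemma}\label{L:key}
For all $\delta',\eps_0>0$ there is $\vs>0$ with the following property. For all finite $\CC_0\subset\CC$ and $S'\subset\Z^d$, there are a finite $S\subset\Z^d$ and an event $\Omega_0$ with $\P(\Omega_0)\ge1-\eps_0$ such that $v\in S+\CK$ whenever
\begin{enumerate}
\item $\omega,\wt\omega\in\Omega_0$ are $(v,v')$-related and $v'\in S'+\CK$;
\item there are $h,\wt h\in\CC_0$ with $\|\wt h\|_{\wt\omega}\le1$ and $C_{\wt\omega}(\wt h)\ge\delta'$, such that $h(m+i)-\wt h(\wt m+i)$ has mean square at most $\vs^2$ on $[-\ell_*,\ell_*]$.
\end{enumerate}
The same holds with the roles of $n$ and $n'$ exchanged.
\end{lemma}

\begin{proof}
Choose $\rho>0$ so that, outside probability $\eps_0/3$, the points $nm$ and $n'm$ are at distance at least $\rho\lambda^k$ from the ends of their tiles. The number $\vs$ will depend only on $\delta'\rho$. In this proof, implied constants depend only on $\sigma$ and $f$.

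\emph{Step 1: two templates are close.} Consider the finitely many vectors
$$i\mapsto h(m+i)\,a_{k,b'}\big(n'(m+i)-x_0'-L_k(v')\big),\qquad h\in\CC_0,\ b'\in\CA,\ v'\in S'\cup\{0\}.$$
The image of each under $P_\omega$ is within $\vs$ of some $\psi^\omega$. These distances are measurable, being determined by countably many inner products. So there is a finite set $\Psi$ such that, outside probability $\eps_0/3$, all these templates can be taken in $\Psi$.

Let $\omega,\wt\omega$ satisfy (1) and (2), with $\Omega_0$ replaced by the complement of the exceptional sets so far and of the null sets in Lemmas~\ref{L:const} and \ref{L:dec}. Let $b,b'$ be the types of the tiles containing $n\wt m$ and $n'\wt m$. We have
$$a_{k,b'}\big(n'(\wt m+i)-\wt x_0'\big)=a_{k,b'}\big(n'(m+i)-x_0'-L_k(v')\big).$$
Multiply the two sides by $\wt h$ and $h$ respectively, and apply $P_{\wt\omega}=P_\omega$. This gives $\psi,\wt\psi\in\Psi$ with $\|\psi^\omega-\wt\psi^{\wt\omega}\|\ll\vs$ and $\|\wt\psi^{\wt\omega}\|\ll1$.

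Write $a_b$ for the template $(a_{k,b})_k$. The two tiles of $\wt\omega$ overlap for a time at least $\rho$. So Lemma~\ref{L:const} gives $\langle\wt\psi^{\wt\omega},a_b^{\wt\omega}\rangle\ge\delta'\rho-O(\vs)$.

Take $w_0$ large in terms of $\Psi$ and $\vs$, and apply Lemma~\ref{L:dec} at $\wt\omega$. For some $r$, the form $[\cdot,\cdot]_{k,w_0,r}$ and its seminorm $|\cdot|$ satisfy
\begin{equation}\label{E:star}
\big|\psi(\cdot+L_k(v))-\wt\psi\big|\ll\vs,\qquad|\wt\psi|\ll1,\qquad[\wt\psi,a_b]\ge\delta'\rho/2 .
\end{equation}
Also $\ell(v)\in[-\ell_*,\ell_*]$.

Let $S_k$ be the set of $v$ with this last property that satisfy \eqref{E:star} for some $\psi,\wt\psi\in\Psi$, $b$ and $r$. It depends measurably on $\omega$. It is enough to show that $S_k$ is always finite modulo $\CK$. Indeed, there is then a finite $S$ with $S_k\subset S+\CK$ outside probability $\eps_0/3$.

\emph{Step 2: finiteness.} Suppose that $S_k$ is infinite modulo $\CK$. Then there are $v_1,v_2\in S_k$ with the same $\psi,\wt\psi,b,r$ such that $v_1-v_2\notin\CK$, the integer $q:=L_k(v_1-v_2)$ is divisible by $W_0$, and $|\ell(v_1-v_2)|$ is as small as we please. Note that $q\ne0$.

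Translation by $q$ preserves the seminorm, so $|\wt\psi(\cdot+q)-\wt\psi|\ll\vs$. For $\theta:=\E_{0\le i<I}\,a_b(\cdot-iq)$ it follows that
\begin{equation}\label{E:lower}
\delta'\rho/2-O(I\vs)\le[\wt\psi,\theta]\ll|\theta| .
\end{equation}
On the other hand, expand $|\theta|^2$ and use Lemma~\ref{L:small} to replace $\nu_{w_0}$ by $\nu_{w_1}\ll\log w_1$, where $w_1\le w_0$. The $k$-tiles of type $b$ occupy a proportion $\gg1$ of the orbit of $y$. So unique ergodicity gives
$$|\theta|^2\ll w_1^{-1/4}+(\log w_1)\Big(\sup_{q'\ge1}\|\E_{0\le i<I}T^{iq'}f\|_{L^2(\mu)}^2+I\,|\ell(v_1-v_2)|\Big).$$
Choose $w_1$ large, then $I$ large using (U), and then $\vs$ small. All three depend only on $\delta'\rho$, and we obtain a contradiction with \eqref{E:lower}.
\end{proof}

\subsection{Coherent pairs never separate}
For $\zeta\in Y$, tile $\R$ by consecutive intervals of lengths $\ell(\zeta_i)$, with tile $0$ starting at $0$. Subdividing $j$ times according to $\sigma$ gives tiles of lengths $\lambda^{-j}\ell(b)$. Let $e_j(\zeta,x)\in\Z^d$ count by type, and with sign, the subdivided tiles between $0$ and the left endpoint of the one containing $x$. Since $e_{j+1}=M_\sigma e_j+O(1)$, the limit
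$$\Phi_\zeta(x):=\lim_{j\to\infty}\lambda'^{-j}\,\ell'(e_j(\zeta,x))$$
is uniform. It is continuous in $x$, because the jumps of the $j$-th term are $O(|\lambda'|^{-j})$. Its increment over an interval depends only on the tiles covering the interval and on the position of the interval in them. Its increment over a tile of type $b$ is $\ell'([b])$.

\begin{proposition}\label{P:same}
For almost every coherent pair, $\Phi_\zeta=\Phi_{\wt\zeta}$ and $\Phi_{\zeta'}=\Phi_{\wt\zeta'}$.
\end{proposition}

\begin{proof}
Let $v_j(x):=e_j(\wt\zeta,x)-e_j(\zeta,x)$, and define $v_j'$ from $\zeta',\wt\zeta'$ in the same way. For fixed $j$ and $t$, almost surely $\omega_{j,t}$ and $\wt\omega_{j,t}$ are $\big(v_j(s+ut),v'_j(s'+u't)\big)$-related. By Lemma~\ref{L:const}, the functionals $A$ and $C$ are the same at $\wt\omega_{j,t}$ as at $\wt\omega$.

Let $S_D:=(\Z^d\cap[-D,D]^d)+\CK$. On a bounded interval, the functions $v_j$ depend only on finitely many letters of $\zeta$ and $\wt\zeta$. By a diagonal argument there is a sequence of $J$ along which, for all $D,\zeta,\wt\zeta$, the functions
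$$x\mapsto\E_{0\le j<J}\,\one_{S_D}(v_j(x))$$
converge weakly on bounded intervals. Call the limit $r_D$ and put $r:=\sup_Dr_D$. Define $r'_D$ and $r'$ similarly.

Fix $\delta',\eps_0,D'$ and $t_0>0$, and take $\vs$ from Lemma~\ref{L:key}. For a $\delta'$-coherent pair, compactness gives a finite $\CC_0$ and $j_0$ such that condition (2) of that lemma holds for $\omega_{j,t},\wt\omega_{j,t}$ whenever $|t|\le t_0$ and $j\ge j_0$. Outside probability $\eps_0$, the same $\CC_0$ and $j_0$ serve for all such pairs. The lemma then gives $D$ such that, for all these $j$ and $t$,
$$\P\big(\text{the pair is $\delta'$-coherent},\ v'_j(s'+u't)\in S_{D'},\ v_j(s+ut)\notin S_D\big)\le3\eps_0 .$$
Average over $j$ and integrate over $t$. By Fatou's lemma and weak lower semicontinuity,
$$\E\Big(\one_{\delta'\text{-coherent}}\int_{-t_0}^{t_0}\big(r'_{D'}(s'+u't)-r(s+ut)\big)_+\,dt\Big)\le6t_0\eps_0 .$$
Let $\eps_0\to0$, then exhaust the other parameters, and argue symmetrically. For almost every coherent pair we get
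\begin{equation}\label{E:profile}
r(s+ut)=r'(s'+u't)\quad\text{for almost every }t\in\R .
\end{equation}

On tile $0$ we have $v_j=0$, and so $r=1$. Consider the largest open interval that contains the interior of this tile and on which $r=1$ almost everywhere. A finite endpoint of this interval is determined by finitely many letters of $\zeta$ and $\wt\zeta$. So it belongs to a fixed countable set $\mathcal T$, and the same is true for $r'$. By \eqref{E:profile}, a finite endpoint would give $\tau,\tau'\in\mathcal T$ with $(s-\tau)/u=(s'-\tau')/u'$. Lemma~\ref{L:trans} excludes this. Hence $r=r'=1$ almost everywhere on $\R$.

If $\Phi_\zeta(x)\ne\Phi_{\wt\zeta}(x)$, then $|\ell'(v_j(x))|\to\infty$. Since $\ell'$ is bounded on each $S_D$, we have $r=0$ at almost every such $x$. So the set of these $x$ is null, and by continuity it is empty. The same argument applies to $\zeta',\wt\zeta'$.
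\end{proof}

\subsection{Proof of Theorem~\ref{T:II}}
Take $\vs$ small, and take a pair that satisfies the conclusions of Propositions~\ref{P:growth} and \ref{P:same}. Let $\Phi$ be the function attached as above to the finite word $\sigma^j(b)$, on $[0,\lambda^j\ell(b)]$. The two occurrences of this word are displaced by a real number $\Delta$ with $1\ll\Delta\ll\vs\lambda^j$. By Proposition~\ref{P:same}, $\Phi(x+\Delta)-\Phi(x)$ is constant on its domain.

If $\vs$ is small enough, then $\sigma^j(b)$ contains every word of $Y$ of length $O(\Delta)$. So $\Phi_\zeta(x+\Delta)-\Phi_\zeta(x)$ takes the same constant value for all $\zeta\in Y$ and $x\in\R$. Therefore $\Phi_\zeta(x)=\alpha x+O(1)$ for some complex $\alpha$, uniformly in $\zeta$ and $x$. Evaluating across the word $\sigma^i(b)$, for any letter $b$, gives
$$\lambda'^i\ell'([b])=\alpha\lambda^i\ell(b)+O(1)\qquad(i\to\infty).$$
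Since $1<|\lambda'|<\lambda$, this forces $\alpha=0$ and then $\ell'=0$, a contradiction. \qed

\section{Uniform total ergodicity and the examples}

\subsection{Proof of Proposition~\ref{P:U}}
We may assume that $f$ is locally constant and bounded by $1$. Write $A_I:=\E_{0\le i<I}T^{iq}$ and fix a large integer $K$. All constants below are independent of $q$ and $K$.

The spectral theorem gives $\sum_j\|A_{K^j}f-A_{K^{j+1}}f\|^2\ll1$. So there is $I=K^j$, with $j\le K^2$, such that $\phi:=A_If$ is within $O(1/K)$ of $A_{KI}f$. Hence
\begin{equation}\label{E:inv}
\|T^{iq}\phi-\phi\|\ll1/K\quad\text{for }|i|\ll I .
\end{equation}

The function $\phi$ depends on $O(Iq)$ consecutive coordinates. Choose $k$ with $\lambda^k\asymp Iq$ such that all $k$-tiles are at least ten times longer than this window. Let $[\mathsf w]$ be one of the return vectors that make up $v$, and put $h:=T^{L_k([\mathsf w])}\phi-\phi$.

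The function $h$ vanishes on the set $E$ of points whose origin lies in the middle third of the first tile of an occurrence of $\sigma^k(\mathsf w\mathsf w_1)$. Every orbit meets $E$ in intervals of length $\gg\lambda^k$ and at least $q$, with gaps $O(\lambda^k)$. So $A_{CI}\one_E\gg1$ everywhere, for a suitable $C$. By \eqref{E:inv},
$$\|h\|^2\ll\int|h|^2A_{CI}\one_E\,d\mu=\E_{0\le i<CI}\int_E|T^{-iq}h-h|^2\,d\mu\ll K^{-2}.$$
Since $L_k(v)=\pm1$, we get $\|T\phi-\phi\|\ll1/K$. Therefore
$$\|\phi\|\le\|\E_{0\le i<\sqrt K}\,T^if\|+O(K^{-1/2}).$$
The same bound holds for $\|A_{I'}f\|$ whenever $I'\ge K^{K^2+1}$. It is independent of $q$, and it tends to $0$ by the ergodic theorem. \qed

\subsection{Proof of Corollary~\ref{C:iet}}
The map $T$ satisfies Keane's condition, and its orbits are coded by the subshift of a primitive substitution whose Perron eigenvalue is the dilatation. Cylinder sets are intervals whose lengths tend to $0$. So it is enough to check (D) and (U). Condition (D) holds because $\lambda$ has another conjugate outside the unit circle.

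The matrix $M_\sigma$ is unimodular and preserves the intersection form with entries $\operatorname{sign}(j-i)$; see \cite{Ve}. As $d$ is odd, the kernel of this form is spanned by $v=(1,-1,\dots,-1,1)$. So $M_\sigma v=\pm v$ and $L_k(v)=\pm1$.

It remains to show that the return vectors generate $\Z^d$. Let $\xi\colon\Z^d\to\R/\Z$ be a homomorphism that vanishes on them. Then there is a function $t$ on $\CA$ with $t(b')-t(b)=\xi([b])$ whenever $bb'$ occurs in $Y$. By Keane's condition, each discontinuity of $T$ is interior to the image of one of the intervals. So adjacent intervals have a common predecessor. Hence $t$ is constant and $\xi=0$. \qed

\end{document}
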